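\documentclass[12pt]{amsart}

\usepackage{amssymb, hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\bA{{\mathbb A}}
\newcommand\bG{{\mathbb G}}
\newcommand\bP{{\mathbb P}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bZ{{\mathbb Z}}

\newcommand\cB{{\mathcal B}}
\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cO{{\mathcal O}}
\newcommand\cV{{\mathcal V}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\PGL}{PGL}
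\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}

\numberwithin{equation}{section}

\title{The index of homogeneous varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\maketitle

\noindent
{\sc Abstract.} For a smooth algebraic group $G$ over a field $k$, let
$\tau(G)$ be the least common multiple of the indices of all
$G$-homogeneous varieties over all field extensions of $k$. We compute
$\tau(G)$ for every split group, in every characteristic and with no
restriction on the stabilizers. It depends only on the Weyl group; it
equals $n!$ for $\SL_n$, and $2^8 \cdot 3^4 \cdot 5^2 \cdot 7$ for $E_8$.
For arbitrary $G$, we show that $\tau(G)$ is finite if and only if $G$
is linear, and we determine its prime divisors. The case where
$\tau(G) = 1$ sharpens the classification of very special groups by
Brion and Peyre.

\section{Introduction}
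\label{sec:int}

Let $G$ be a smooth algebraic group over a field $k$. Brion and Peyre
call $G$ \emph{very special} if its homogeneous varieties, over all
field extensions of $k$, have rational points. Their main result
\cite[Thm.~2]{BP} states that this happens exactly when $G$ is a split
solvable linear group; that such a group is very special goes back to
Rosenlicht (see \cite[Thm.~10]{Rosenlicht}, and also \cite{Brion}).

For any other group, one may ask how far a homogeneous variety can be
from having a rational point. Recall that the \emph{index} $\ind(X)$
of a variety $X$ is the greatest common divisor of the degrees of its
closed points. We set
\[ \tau(G) := \lcm \, \{ \ind(X) \}, \]
where $X$ runs over the $G_K$-homogeneous $K$-varieties, and $K$ over
the field extensions of $k$. This number also has a birational meaning.
If $G$ is connected, then by \cite[Prop.~1]{BP}, it is the least
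positive integer $d$ (if there is one) such that the rational quotient
of every $G$-variety admits an integral combination of rational
multisections of total degree $d$.

We say that a connected linear group is \emph{split} if it is an
extension of a split semisimple group by a split solvable group. This
holds for all connected linear groups if $k$ is algebraically closed.
Our main result gives the value of $\tau$ for these groups:

\begin{theorem}\label{thm:split}
Let $G$ be a split connected linear algebraic group over an arbitrary
field. Let $W$ be its Weyl group, and $V$ the reflection representation
of $W$ over $\bQ$. For each prime $\ell$, denote by $e_\ell$ the
codimension in $V$ of the subspace fixed by a Sylow $\ell$-subgroup of
$W$. Then
\[ \tau(G) = \prod_\ell \ell^{\, e_\ell/(\ell - 1)}. \]
\end{theorem}

This number divides $|W|$, and is multiplicative over the irreducible
factors of $W$. It equals $(n+1)!$ in type $A_n$, and $2^n$ times the
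odd part of $n!$ in types $B_n$, $C_n$, $D_n$. In the exceptional types,
its values are as follows:
\[
\begin{array}{c|c|c|c|c}
G_2 & F_4 & E_6 & E_7 & E_8 \\ \hline
\rule{0pt}{2.6ex} 2^2 \cdot 3 & 2^4 \cdot 3^2 & 2^5 \cdot 3^3 \cdot 5 &
2^7 \cdot 3^3 \cdot 5 \cdot 7 & 2^8 \cdot 3^4 \cdot 5^2 \cdot 7
\end{array}
\]

For arbitrary groups, we obtain a version of the theorem of Brion and
Peyre at each prime, the characteristic included:

\begin{theorem}\label{thm:gen}
Let $G$ be a smooth algebraic group. Then $\tau(G)$ is finite if and
only if $G$ is linear. Moreover, for any prime $\ell$, these two
conditions are equivalent:

\begin{enumerate}

\item[{\rm (i)}] Over every field extension $K/k$, every
$G_K$-homogeneous variety has a closed point of degree prime to $\ell$.

\item[{\rm (ii)}] $G$ is linear, $\ell$ divides neither $|\pi_0(G)|$
nor $|W|$, and $G^0$ becomes split over a finite extension of $k$ of
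degree prime to $\ell$.

\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:vs}
We have $\tau(G) = 1$ if and only if $G$ is a split solvable linear group.
\end{corollary}

So rational points may be replaced with zero-cycles of degree $1$ in
\cite[Thm.~2]{BP}. For a single homogeneous variety the two conditions
differ, as shown by Florence \cite{Florence}.

If $X$ runs over the $G$-torsors only, then one gets the torsion index
of Grothendieck \cite{Grothendieck}; see \cite{ORS} for a recent account
and for some variants. The torsion index is $1$ for $\SL_n$, and
$2^6 \cdot 3^2 \cdot 5$ for $E_8$ by a theorem of Totaro \cite{Totaro}.
It is the index of one versal torsor. Homogeneous varieties, by contrast,
form infinitely many families, so that even the finiteness of $\tau(G)$
needs a proof. The closest earlier result that we know of is due to
Bresciani \cite[Thm.~1]{Bresciani}, and is phrased in terms of fields of
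moduli. In characteristic $0$, it gives a uniform bound for the least
degree of a closed point on $\PGL_n$-homogeneous varieties with finite
stabilizers. That bound relies on Jordan's theorem and is extremely
large. Theorem \ref{thm:split} concerns the greatest common divisor of
the degrees rather than their minimum, and gives the optimal bound.

We prove Theorem \ref{thm:split} one prime $\ell$ at a time. After some
reductions in Section \ref{sec:first}, the lower bound is obtained in
Section \ref{sec:tori} from torsors under tori. In Section \ref{sec:tame},
we prove the upper bound when $\ell$ is not the characteristic, by means
of a Koszul complex on a quotient of the flag variety. The remaining
prime involves imperfect fields and non-smooth stabilizers. It is handled
in Section \ref{sec:compl}, by using a reduction theorem for gerbes
proved in Section \ref{sec:gerbes}. Theorem \ref{thm:gen} and its
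corollary are derived in Section \ref{sec:gen}.

\medskip

\noindent
{\bf Notation and conventions.}
We denote by $p \geq 0$ the characteristic of $k$, and by $K$ a field
extension of $k$, with algebraic closure $\bar{K}$, separable closure
$K_s$ and absolute Galois group $\Gamma_K$. An algebraic group is
\emph{linear} if it is smooth and affine. Subgroups, centralizers and
stabilizers are meant as schemes, and cohomology is fppf cohomology. We
write $|\pi_0(G)|$ for the number of geometric components of $G$, and
$W$ for the Weyl group of $G^0_{\bar{k}}$.

A $G_K$-\emph{homogeneous variety} is a nonempty smooth quasi-projective
$K$-scheme with an action of $G_K$ which is transitive on
$\bar{K}$-points. We do not require it to be connected; this matters
only for disconnected $G$. Until it is known to be finite, $\tau(G)$ is
viewed as a supernatural number. The $\ell$-adic valuation is denoted by
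$v_\ell$.

We say that $K$ is $\ell$-\emph{closed} if the degree of each of its
finite extensions is a power of $\ell$. Then $K$ is infinite, $\Gamma_K$
is a pro-$\ell$-group, and $K$ is perfect unless $\ell = p$. Every field
has an $\ell$-closed extension which is a union of finite extensions of
degree prime to $\ell$; passing to it does not change $v_\ell(\ind(X))$.

\section{Proof of Theorem \ref{thm:split}: first steps}
\label{sec:first}

We begin with some formal properties of $\tau$.

\begin{lemma}\label{lem:formal}
Let $G$ be a smooth algebraic group.

\begin{enumerate}

\item[{\rm (i)}] $\tau(G)$ is divisible by $\tau(Q)$ for any quotient
group $Q$ of $G_K$.

\item[{\rm (ii)}] If $R \subset G$ is a split solvable normal subgroup,
then $\ind(X) = \ind(X/R)$ for any homogeneous variety $X$. Hence
$\tau(G) = \tau(G/R)$.

\item[{\rm (iii)}] $\tau(G)$ divides
$|\pi_0(G)| \cdot [k':k] \cdot \tau(G^0_{k'})$ for any finite extension
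$k'/k$.

\item[{\rm (iv)}] $\tau(G)$ is divisible by $\tau(G^0_{k_s})$.

\item[{\rm (v)}] $\tau(G)$ is divisible by $\tau(S)$ for any subtorus
$S$ of $G_K$.

\end{enumerate}
\end{lemma}

\begin{proof}
(i) is clear.

(ii) The quotient $X \to X/R$ exists, and its fibers are homogeneous
varieties under $R$ (see the proof of \cite[Lem.~3]{BP}). They have
rational points by Rosenlicht's theorem.

(iii) Let $X$ be $G_K$-homogeneous. The $K$-scheme $(X/G^0) \otimes_k k'$
is finite, of degree dividing $|\pi_0(G)| \cdot [k':k]$. If $F$ is the
residue field of one of its points, then $F$ contains $k'$, and $X_F$
contains a $G^0_F$-homogeneous variety. So $\ind(X)$ divides
$[F:K] \, \tau(G^0_{k'})$. Finally, the degree of our finite scheme is an
integral combination of the $[F:K]$.

(iv) We may assume $k = k_s$, so that every component of $G$ has a
rational point. If $Z$ is $G^0_K$-homogeneous, then the
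$G_K$-homogeneous variety $G \times^{G^0} Z$ is a disjoint union of
copies of $Z$.

(v) After enlarging $K$, consider an $S$-homogeneous $K$-variety $Z$. It
is a torsor under a quotient $S'$ of $S$. Let $n$ be the degree of a
Galois splitting field of $S$; then $n$ kills $H^1(F,S)$ for any field
extension $F/K$. Let $S$ act on $Z$ through the composition $\varphi$ of
the $n$th power map of $S$ with the quotient map $S \to S'$. This action
is still transitive, and hence $X := G_K \times^S Z$ is homogeneous. An
$F$-point of $G_K/S$ yields a class $\gamma \in H^1(F,S)$, and the fiber
of $X \to G_K/S$ at this point is an $S'$-torsor of class
$[Z_F] + \varphi_*(\gamma) = [Z_F]$. So $X$ and $Z$ have points over the
same fields.
\end{proof}

By (ii), it suffices to prove Theorem \ref{thm:split} for split
semisimple groups. Our upper bounds will come from a known relation
between the index and Euler characteristics. It belongs to a method
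developed by Haution \cite{Haution} and by Esnault, Levine and Wittenberg
\cite{ELW}; we recall its proof from \cite[\S 4]{Kollar}.

\begin{lemma}\label{lem:todd}
Let $Y$ be a projective $K$-scheme, and $\cF$ a coherent sheaf on $Y$
with support of dimension at most $d$. Assume either that $Y$ is smooth
and $\cF = \cO_Y$, or that $K$ is perfect and $\ell \neq p$. Then
\[ v_\ell(\chi(Y,\cF)) \geq v_\ell(\ind(Y)) - \frac{d}{\ell - 1}. \]
\end{lemma}

\begin{proof}
The $d$th Todd polynomial has denominator
$\prod_\ell \ell^{\lfloor d/(\ell-1) \rfloor}$ (see
\cite[Lem.~1.7.3]{Hirzebruch}), and Chern numbers are degrees of
zero-cycles. So the first case follows from the Riemann--Roch theorem.
In the second case, every integral closed subscheme of $Y$ has a smooth
projective alteration of degree prime to $\ell$, by Gabber's theorem
\cite[Thm.~2.1]{IT}. By induction on $d$, it follows that $\chi(Y,\cF)$
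is a $\bZ_{(\ell)}$-linear combination of numbers $\chi(Z,\cO_Z)$, where
$Z$ is smooth and projective of dimension at most $d$, and maps to $Y$.
As $\ind(Y)$ divides $\ind(Z)$, we conclude by the first case.
\end{proof}

\section{Torsors under tori}
\label{sec:tori}

In this section, $\ell$ is any prime, possibly equal to $p$.

Let $P$ be a finite group acting on a finite set $\Omega$. Let $c$ be a
permutation of $\Omega$ which commutes with $P$ and consists of $d$
cycles of length $\ell$. Denote by $\bar\Omega$ the set of these cycles,
and by $M(\Omega)$ the cokernel of the map
$\bZ[\bar\Omega] \to \bZ[\Omega]$ sending each cycle to the sum of its
elements. This is a $P$-lattice of rank $(\ell - 1)d$.

\begin{lemma}\label{lem:norm}
Assume that $P$ acts transitively on the $\ell^d$ sections of
$\Omega \to \bar\Omega$. Let $T$ be a torus over a field $K_0$, split by
a Galois extension $K_1$ with group $P$, and let $M$ be its character
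lattice. If $M_\bQ$ has a $P$-submodule isomorphic to $M(\Omega)_\bQ$,
then $\ell^d$ divides $\tau(T)$.
\end{lemma}

\begin{proof}
The torus $S$ with character lattice $M(\Omega)$ is a quotient of $T$.
It is also the kernel of the norm map $T_\Omega \to T_{\bar\Omega}$
between the tori with character lattices $\bZ[\Omega]$ and
$\bZ[\bar\Omega]$. The generic fiber of this map is an $S$-torsor $Z$
over $K := K_0(T_{\bar\Omega})$. We show that $\ell^d$ divides the degree
$m$ of any finite extension $F/K$ over which $Z$ has a point.

View $T_{\bar\Omega}$ as an open subset of an affine space $\bA$ over
$K_0$, such that $\bA_{K_1}$ has coordinates $a_i$ ($i \in \bar\Omega$)
permuted by $P$. An $F$-point of $Z$ is a family of units
$x_\omega \in F \otimes_{K_0} K_1$ ($\omega \in \Omega$) such that
\[ \sigma(x_\omega) = x_{\sigma \omega} \quad (\sigma \in P), \qquad
\prod_{\omega \in i} x_\omega = a_i \quad (i \in \bar\Omega). \]
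Let $Y$ be the base change to $K_1$ of the normalization of $\bA$ in $F$.
For each $\omega$, consider the fractional ideal
\[ J_\omega := (1, \ x_\omega, \ x_\omega x_{c\omega}, \ \ldots, \
x_\omega x_{c\omega} \cdots x_{c^{\ell-2}\omega}) \]
on $Y$. Since the $a_i$ are regular functions, we have
$x_\omega J_{c\omega} \subset J_\omega$. Let $Y'$ be the blow-up of the
product of all the $J_\omega$. Then $P$ acts on $Y'$, each $J_\omega$
becomes invertible, and the morphism $Y' \to \bA_{K_1}$ is proper and
generically finite of degree $m$. The ideals
$x_\omega J_{c\omega} J_\omega^{-1}$ define effective Cartier divisors
$D_\omega$ on $Y'$, which satisfy
\[ \sigma(D_\omega) = D_{\sigma\omega}, \qquad
\sum_{\omega \in i} D_\omega = \operatorname{div}(a_i). \]

Let $s$ be a section of $\Omega \to \bar\Omega$. The intersection of the
supports of the $d$ divisors $D_{s(i)}$ lies in the fiber of $Y'$ at the
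origin, and hence is proper. So these divisors have an intersection
number $m_s \in \bZ$ over $K_1$, which does not depend on their order
(see \cite[\S 2.4]{Fulton}). Therefore $m_{\sigma s} = m_s$ for all
$\sigma \in P$, and all the $m_s$ are equal. Their sum is the
intersection number of the $\operatorname{div}(a_i)$, which is $m$ by
the projection formula. Thus, $m = \ell^d m_s$.
\end{proof}

We will apply this lemma to subgroups of $W$ provided by the following:

\begin{lemma}\label{lem:roots}
$W$ has a reflection subgroup $W'$ of rank $e_\ell$ whose irreducible
factors are of types $A_{\ell^m - 1}$, for various $m$.
\end{lemma}

\begin{proof}
We may assume $W$ irreducible. It suffices to find a subgroup $W'$ of the
required type, contained in a reflection subgroup $W''$ of the same rank
and of index prime to $\ell$ in $W$. Indeed, a Sylow $\ell$-subgroup of
the symmetric group $S_{\ell^m}$ is transitive. Hence a Sylow
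$\ell$-subgroup of $W'$ has the same fixed vectors as $W'$, so that
$\operatorname{rk}(W') \leq e_\ell \leq \operatorname{rk}(W'')$.

In type $A_{n-1}$, and in types $B_n$, $C_n$, $D_n$ with $\ell$ odd,
write $n = \sum_j \ell^{m_j}$ where each power occurs fewer than $\ell$
times, and take $W' = W'' = \prod_j S_{\ell^{m_j}}$. If $\ell = 2$, take
$W'' = W$ in types $B_n$, $C_n$, $D_n$, and $W'$ of type $A_1^n$, except
for $D_n$ with $n$ odd where we take $A_1^{n-3} A_3$. In the exceptional
types, $W'$ is trivial if $\ell \nmid |W|$, and is otherwise given by the
table
\[
\begin{array}{c|cccc}
 & \ell = 2 & \ell = 3 & \ell = 5 & \ell = 7 \\ \hline
\rule{0pt}{2.6ex} G_2 & A_1^2 & A_2 & & \\
F_4 & A_1^4 & A_2^2 & & \\
E_6 & A_1^2 A_3 \subset D_5 & A_2^3 & A_4 & \\
E_7 & A_1^7 & A_2^3 \subset E_6 & A_4 & A_6 \\
E_8 & A_1^8 & A_2^4 & A_4^2 & A_6
\end{array}
\]
In the two entries showing an inclusion, $W''$ is the larger group, of
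index $27$ and $56$ respectively. In the others, $W'' = W$ if $W'$ has
full rank, and $W'' = W'$ if not.
\end{proof}

\begin{proposition}\label{prop:lower}
If $G$ is split semisimple, then $\ell^{\, e_\ell/(\ell-1)}$ divides
$\tau(G)$.
\end{proposition}

\begin{proof}
Consider the rooted tree of words of length at most $m$ in the alphabet
$\bZ/\ell\bZ$. Let $\Omega$ be the set of nonempty words, and let $c$ add
$1$ to the last letter. Then $\bar\Omega$ is identified with the set of
words of length less than $m$, and $d = (\ell^m - 1)/(\ell - 1)$. Let $P$
be the group of automorphisms of the rooted tree that commute with $c$.
Its elements are given by $g(wa) = g(w)(a + t_w)$ for arbitrary
$t_w \in \bZ/\ell\bZ$, where $w \in \bar\Omega$ and $a$ is a letter. So
$|P| = \ell^d$, and the section $w \mapsto w0$ has trivial stabilizer.
Thus, $P$ is transitive on sections. Its action on the words of length
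$m$ embeds $P$ in $S_{\ell^m}$ as a Sylow subgroup. Moreover,
$M(\Omega)_\bQ$ is the restriction of the reflection representation,
since the words of lengths $1, \ldots, m-1$ cancel in the virtual module
$\bQ[\Omega] - \bQ[\bar\Omega]$.

Now take the product of these groups, and the disjoint union of these
sets, over the factors of the group $W'$ of Lemma \ref{lem:roots}. We
obtain a Sylow $\ell$-subgroup $P$ of $W'$ and a $P$-set $\Omega$ with
$d = e_\ell/(\ell-1)$, such that $P$ is transitive on sections and
$M(\Omega)_\bQ$ embeds in $V$.

Let $T \subset G$ be a split maximal torus, and $N_P$ the preimage of $P$
in its normalizer. Then $K_1 := k(G/T)$ is Galois over $K_0 := k(G/N_P)$
with group $P$. The generic point of $G/N_P$ defines a maximal torus of
$G_{K_0}$, which is split by $K_1$ and has rational character module $V$.
We conclude by Lemmas \ref{lem:norm} and \ref{lem:formal} (v).
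\end{proof}

We have also seen that $\ell^{\, e_\ell/(\ell-1)}$ is the $\ell$-part of
$|W'|$. This gives the values listed after Theorem \ref{thm:split}.

\section{Primes different from the characteristic}
\label{sec:tame}

In this section, $\ell \neq p$ and $K$ is $\ell$-closed. We consider a
split semisimple $K$-group $G$ and a $G$-homogeneous variety $X$. The
next lemma is a form of Springer's reduction to finite stabilizers
\cite[Thm.~3.4]{Springer}.

\begin{lemma}\label{lem:springer}
There exist a finite Galois extension $L/K$, a point $x \in X(L)$ and a
finite $\ell$-subgroup $E \subset G(L) \rtimes \Gal(L/K)$ which fixes $x$
and maps onto $\Gal(L/K)$.
\end{lemma}

\begin{proof}
Choose $x \in X(\bar{K})$. View $G(\bar{K}) \rtimes \Gamma_K$ as a
topological group, where $G(\bar{K})$ is discrete. Consider the open
subgroups $\cE$ that fix $x$, map onto $\Gamma_K$, and meet $G(\bar{K})$
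in a Zariski closed subgroup $H$. The stabilizer of $x$ is one of them.
Choose one for which $\dim(H)$ is minimal.

The normalizer in $\cE$ of a maximal torus of $H$ is again such a
subgroup, by the conjugacy of maximal tori. So this torus is normal in
$H^0$, and $H^0$ is nilpotent. Put $H' := [H^0,H^0]$ and $A := H^0/H'$.
Then $\cE/H'$ is an extension of the profinite group $\Pi := \cE/H^0$ by
the discrete module $A$. The quotient of $A$ by its torsion subgroup is
uniquely divisible. Hence there is a continuous section
$s : \Pi \to \cE/H'$ whose cocycle takes torsion values; these lie in a
finite submodule $A_0$. The preimage in $\cE$ of the open subgroup
$A_0 \, s(\Pi)$ belongs to our family, and meets $G(\bar{K})$ in a finite
extension of $H'$. So $H' = H^0$, and $H^0$ is trivial.

Thus, $\cE$ is compact, and only finitely many elements of $G(\bar{K})$
occur as components of its elements. Choose $L$ over which these elements
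and $x$ are rational, and let $E$ be a Sylow $\ell$-subgroup of the image
of $\cE$ in $G(L) \rtimes \Gal(L/K)$. It maps onto the $\ell$-group
$\Gal(L/K)$.
\end{proof}

Choose a split maximal torus and a Borel subgroup $T \subset B \subset G$.
Let $\Phi^+$ be the set of roots of $B$. For a set $I$ of simple roots,
let $W_I \subset W$ be the subgroup generated by the corresponding
reflections.

\begin{proposition}\label{prop:tame}
For any set $I$ of simple roots, we have
\[ v_\ell(\ind(X)) \leq v_\ell([W:W_I]) + \frac{|I|}{\ell - 1}. \]
\end{proposition}

\begin{proof}
Take $L$, $x$, $E$ as in Lemma \ref{lem:springer}, and put
$H := E \cap G(L)$. The group $E$ acts on the $K$-schemes $G_L$ and
$\cB := (G/B)_L$ via $(h,\sigma) \cdot g = h \, \sigma(g)$. Let
$\pi : \cB \to Y := \cB/E$ be the quotient. Then $Y$ is a projective
$K$-variety, and $Y_L = H \backslash \cB$. The morphism $G_L \to X$,
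$g \mapsto g^{-1} \cdot x$ is $E$-invariant, and so we get morphisms
\[ X \longleftarrow G_L/E \longrightarrow Y. \]
The geometric fibers of the second one are, as sets, the orbits of $B$
acting on the right. Since $K$ is perfect, the reduced fiber at a closed
point $y$ is a $B$-homogeneous variety over $K(y)$, and hence has a
$K(y)$-point. Thus, $\ind(X)$ divides $\ind(Y)$.

Let $\cV$ be the homogeneous vector bundle on $\cB$ associated with the
$B$-module
\[ \mathfrak{g} \Big/
\Big( \mathfrak{b} \oplus \bigoplus_{\alpha \in I}
\mathfrak{g}_{-\alpha} \Big). \]
It is the quotient of the tangent bundle by a subbundle of rank $|I|$.
The zero loci of the sections of $\cV$ given by elements of
$\mathfrak{g}$ are among the Hessenberg varieties of \cite{DPS}. But
$\cV$ may have no nonzero $E$-invariant section, and so we twist it. Fix
an ample line bundle $\cO(1)$ on $Y$, and use the same notation for its
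pull-back to $\cB$. Put $\cF_i := (\pi_* \Lambda^i \cV^\vee)^E$ and
\[ Q(m) := \sum_i (-1)^i \, \chi(Y, \cF_i(-im)) \qquad (m \in \bZ). \]
This is a polynomial in $m$ with rational coefficients. We will use
repeatedly that taking invariants under $E$ or $H$ is exact, as
$\ell \neq p$.

\smallskip

\emph{Step 1: $Q(0) = [W:W_I]$.} By Galois descent, $Q(0)$ is the
dimension of the $H$-invariants in the virtual $G_L$-module
\[ \sum_{i,j} (-1)^{i+j} \, H^j(\cB, \Lambda^i \cV^\vee). \]
Weyl's formula for Euler characteristics holds in any characteristic (see
\cite[II.5.10]{Jantzen}): for the bundle associated with a $B$-module
$N$, it gives the character
$\sum_{w \in W} w \big( \ch(N) / \prod_{\alpha \in \Phi^+}
(1 - e^\alpha) \big)$. The weights of the fiber of $\cV^\vee$ are the
elements of $\Phi^+ \setminus I$. So our virtual module has character
\[ \sum_{w \in W} \, \prod_{\alpha \in I} \frac{1}{1 - e^{w\alpha}}. \]
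The partial sum over $W_I$ equals $1$. Indeed, it is the fixed point
formula for the equivariant Euler characteristic of the structure sheaf
of a smooth complete toric variety, whose fan consists of the Weyl
chambers of $W_I$. Summing over cosets, we see that the virtual module is
$[W:W_I]$ times the trivial module.

\smallskip

\emph{Step 2: for $m \gg 0$, some $E$-invariant section of $\cV(m)$ has a
zero locus of dimension at most $|I|$.} Take $m$ so large that
$(\pi_* \cV)^E(m)$ is generated by its space of global sections $\Sigma$.
Then $\Sigma_{\bar{K}}$ is the space of $H$-invariant sections of
$\cV(m)$ on $(G/B)_{\bar{K}}$. Let $b \in (G/B)(\bar{K})$, with
stabilizer $A \subset H$. Restricting $\cV$ to the orbit $H \cdot b$ and
taking invariants, we see that the evaluation map
$\Sigma_{\bar{K}} \to \cV(m)_b$ has image $\cV(m)_b^A \simeq \cV_b^A$.

Now let $Z$ be an irreducible component of the locally closed set of
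points with stabilizer $A$. As $A$ fixes $Z$ pointwise, we have for all
$b \in Z$
\[ \dim(Z) \leq \dim \, (T_b (G/B))^A \leq \dim(\cV_b^A) + |I|. \]
Hence the pairs $(b,s) \in Z \times \Sigma_{\bar{K}}$ such that
$s(b) = 0$ form a set of dimension at most $\dim(\Sigma) + |I|$. There
are finitely many such $Z$, and so the zero locus of a general $s$ has
dimension at most $|I|$. Since $K$ is infinite, we may take
$s \in \Sigma$.

\smallskip

\emph{Step 3.} For such a section $s$, the Koszul complex
$\Lambda^\bullet (\cV(m)^\vee)$ is $E$-equivariant, and exact outside the
zero locus. Taking direct images and invariants yields a complex on $Y$
with terms $\cF_i(-im)$, whose homology is supported in dimension at most
$|I|$. By Lemma \ref{lem:todd}, it follows that
\[ v_\ell(\ind(Y)) \leq v_\ell(Q(m)) + \frac{|I|}{\ell - 1}
\qquad (m \gg 0). \]
Take for $m$ a large power of $\ell$. Then
$v_\ell(Q(m)) = v_\ell(Q(0))$, and we conclude by Step 1.
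\end{proof}

\section{Minimal gerbes}
\label{sec:gerbes}

In this section, $p > 0$ and $K$ is $p$-closed. Since $K$ may be
imperfect, Springer's reduction does not apply. We will obtain a
substitute which allows non-smooth stabilizers.

By a \emph{gerbe} we mean an algebraic stack $\cG$ of finite type over
$K$, which is an fppf gerbe and satisfies $\cG_{\bar{K}} \simeq BH$ for
an affine algebraic group $H$. We call $H$ the \emph{group} of $\cG$. A
\emph{subgerbe} is a morphism of gerbes $\cG' \to \cG$ which is injective
on automorphism groups, and $\cG$ is \emph{minimal} if all such morphisms
are equivalences. Every gerbe has a minimal subgerbe, as $H$ is
noetherian. We will use two observations about a minimal gerbe $\cG$.

(a) If $\cG$ has a $K$-point, then $H$ is trivial. Indeed, this point is
a subgerbe.

(b) The rigidification of $\cG$ along a flat closed subgroup of its
inertia (see \cite[Thm.~A.1]{AOV}) is minimal, since its subgerbes pull
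back to subgerbes of $\cG$. In particular, the quotients of $H$ by its
neutral component $H^0$, by its center $Z(H)$, and by its $n$th Frobenius
kernel $H_n$ are groups of minimal gerbes.

\begin{proposition}\label{prop:gerbe}
The group $H$ of a minimal gerbe $\cG$ is finite, connected and of
multiplicative type.
\end{proposition}

\begin{proof}
\emph{Step 1: $H$ is connected.} The pro-$p$-group $\Gamma_K$ has
cohomological dimension at most $1$, and hence its extensions by finite
groups split (see \cite[II.2.2 and I.5.9]{Serre}). So every gerbe with
finite \'etale group has a $K$-point. By (a) and (b), $H/H^0$ is trivial.

\smallskip

\emph{Step 2: the assertion holds if $H$ is nilpotent.} Assume first that
$H$ is commutative. Then the inertia descends to a $K$-group, still
denoted by $H$, and $\cG$ has a class in $H^2(K,H)$. The largest
unipotent quotient $U$ of $H$ satisfies $H^2(K,U) = 0$. Indeed, this
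holds for $\alpha_p$, and for smooth commutative unipotent groups in view
of the cohomological dimension of $\Gamma_K$; moreover, $U$ is an
iterated extension of such groups. So $U$ is trivial by (a) and (b), and
$H$ is of multiplicative type. If a torus $S$ is a quotient of $H$, then
the image of the class of $\cG$ in $H^2(K,S)$ is torsion, and hence comes
from a finite subgroup of $S$. By (b), $S$ is trivial. Thus, $H$ is
finite.

In general, $H/Z(H)$ is connected and of multiplicative type by induction
on the nilpotency class. The commutator defines a homomorphism from this
group to the \'etale group $\underline{\Hom}(H/Z(H), Z(H))$. This
homomorphism is trivial, i.e., $H$ is commutative.

\smallskip

\emph{Step 3: $H$ is finite.} Since $H/H_n$ is smooth for $n \gg 0$, it
suffices to show that $H$ is trivial when it is smooth. In that case, the
scheme of maximal tori of $H$ is $H/N_H(S)$, where $S$ is one of them.
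So the pairs consisting of an object $\xi$ of $\cG$ and a maximal torus
of $\Aut(\xi)$ form a subgerbe with group $N_H(S)$. Hence $S$ is normal
in $H$, and $H$ is nilpotent. By Step 2, it is trivial.

\smallskip

We now argue by induction on the order of $H$. In view of Step 2, we may
assume that $H$ is not unipotent, and it suffices to show that $Z(H)$ is
nontrivial. For a scheme or a morphism over a $K$-algebra $R$, we denote
by the superscript $(p)$ the base change under the absolute Frobenius
endomorphism of $R$.

\smallskip

\emph{Step 4: there exist a nontrivial finite $K$-group $D$ of
multiplicative type and closed immersions of groups
\[ j_\xi : D_R^{(p)} \longrightarrow \Aut(\xi)^{(p)}
\qquad (\xi \in \cG(R)), \]
compatible with base change and with isomorphisms of objects.} Recall
that $D^{(p)} \simeq D$ for any $K$-group $D$ of multiplicative type.

If $H \neq H_1$, then $H/H_1$ is of multiplicative type by induction.
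Being commutative, the groups $\Aut(\xi)/\Aut(\xi)_1$ descend to a
$K$-group $D$. The relative Frobenius morphism gives the desired
immersions.

If $H = H_1$, then $\Aut(\xi)$ acts trivially on $\Aut(\xi)^{(p)}$, since
it acts through the relative Frobenius morphism. So the groups
$\Aut(\xi)^{(p)}$ descend to a $K$-group $H'$ of height one, which is not
unipotent. By Engel's theorem, some element of $\Lie(H')$ is not
$p$-nilpotent. The $p$-subalgebra that it generates corresponds to a
commutative $K$-subgroup of $H'$ which is not unipotent. We take for $D$
its largest subgroup of multiplicative type.

\smallskip

\emph{Step 5: $Z(H)$ is nontrivial.} Let $\cG'$ be the stack of pairs
$(\xi,\iota)$, where $\xi \in \cG(R)$ and $\iota : D_R \to \Aut(\xi)$ is
a homomorphism such that $\iota^{(p)} = j_\xi$. It is affine and of
finite type over $\cG$. As the Frobenius endomorphism of $\bar{K}$ is
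bijective, $\cG'$ has a $\bar{K}$-point, for which $\iota$ is a closed
immersion. We claim that $\cG'$ is a gerbe. Its group is then the
centralizer of $\iota(D_{\bar{K}})$ in $H$. So this nontrivial subgroup
is central by the minimality of $\cG$, and we are done.

To prove the claim, we must check that any two objects of $\cG'$ are
locally isomorphic. We may assume that they are of the form $(\xi,\iota)$
and $(\xi,\iota')$, where $\xi$ comes from a finite extension $L$ of $K$.
We view $H$ as the corresponding $L$-group, so that $\Aut(\xi) = H_R$.
The matrices of $\iota$ and $\iota'$ on coordinate rings become equal
when their entries are raised to the $p$th power. Thus,
$\iota \equiv \iota'$ modulo a finitely generated ideal $J \subset R$,
all of whose elements have zero $p$th power. In particular, $J$ is
nilpotent.

Suppose that $\iota \equiv \iota'$ modulo $J^r$, where $r \geq 1$. Their
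difference modulo $J^{r+1}$ is a $1$-cocycle of $D$ with values in
$\Lie(H) \otimes_L J^r/J^{r+1}$. Since $D$ is of multiplicative type,
this is a coboundary. So $\iota$ and $\iota'$ are conjugate modulo
$J^{r+1}$ by some $h \in H(R/J^{r+1})$ such that $h \equiv 1$ modulo
$J^r$ (see \cite[IX.3.2]{SGA3}). Although $H$ is not smooth, $h$ lifts to
$H(R)$. Indeed, $h$ lies in $H_1$, which is isomorphic as a pointed scheme
to
\[ \Spec \, L[t_1, \ldots, t_n]/(t_1^p, \ldots, t_n^p). \]
The coordinates of $h$ lie in $J/J^{r+1}$, and any lifts of them to $J$
have zero $p$th power. Conjugating $\iota$ by a lift of $h$, we get
$\iota \equiv \iota'$ modulo $J^{r+1}$. After finitely many steps, we
obtain $\iota = \iota'$.
\end{proof}

\section{Completion of the proof of Theorem \ref{thm:split}}
\label{sec:compl}

Let $G$ be split semisimple, and $X$ a $G_K$-homogeneous variety. In view
of Proposition \ref{prop:lower}, it remains to show that
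\begin{equation}\label{eqn:upper}
v_\ell(\ind(X)) \leq \frac{e_\ell}{\ell - 1}.
\end{equation}
We may assume that $K$ is $\ell$-closed and $G$ is simply connected.

Suppose first that $\ell \neq p$. Let $V_0 \subset V$ be the subspace
fixed by a Sylow $\ell$-subgroup of $W$. The pointwise stabilizer of
$V_0$ is a parabolic subgroup of $W$, i.e., a conjugate of some $W_I$. It
contains the Sylow subgroup, and its fixed subspace is $V_0$. So
$[W:W_I]$ is prime to $\ell$ and $|I| = e_\ell$. Now (\ref{eqn:upper})
follows from Proposition \ref{prop:tame}.

Suppose now that $\ell = p$. We reduce to tori by using Steinberg's
theorem on rational conjugacy classes, in the spirit of the work of Gille
\cite{Gille} and Raghunathan \cite{Raghunathan} on types of maximal tori.

\begin{lemma}\label{lem:toral}
There exist a maximal torus $T' \subset G_K$ and a $T'$-homogeneous
variety $Z$ with a morphism $Z \to X$.
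\end{lemma}

\begin{proof}
Let $\cG'$ be a minimal subgerbe of the gerbe $[X/G]$, with group $H$.
The algebraic space $X \times_{[X/G]} \cG'$ carries an action of $G$, and
becomes isomorphic to $G/H$ over $\bar{K}$. Hence it is a homogeneous
variety, and it maps to $X$. By Proposition \ref{prop:gerbe}, we may thus
assume that the stabilizer $H$ of a point $x \in X(K_s)$ is connected and
of multiplicative type.

The centralizer $C_G(H)$ is then smooth, and $H$ is a central subgroup of
multiplicative type of $C_G(H)^0$. So $H$ lies in every maximal torus of
$C_G(H)$. It follows that these tori are maximal in $G_{K_s}$.

Let $G$ act on itself by conjugation. The equivariant morphisms
$X \to G_K$ form a group functor $C$, and evaluation at $x$ identifies
$C_{K_s}$ with $C_G(H)$. By Galois descent, $C$ is a linear $K$-group.
Choose a maximal torus $S$ of $C$. Since $K$ is infinite, $S(K)$ is dense
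in $S$. So there exists $f \in S(K)$ such that $f(x)$ is regular
semisimple in $G$, with centralizer $S_{K_s}$. Over $K_s$, the morphism
$f : X \to G_K$ is the projection of $G/H$ onto the conjugacy class
$G/S_{K_s}$ of $f(x)$.

This class contains a point $g \in G(K)$. Indeed, the fundamental
characters of $G$ pull back under $f$ to invariant functions on $X$,
i.e., to elements of $K$. Steinberg's cross-section is defined over $K$,
and these characters map it isomorphically onto affine space (see
\cite[Thms.~1.4 and 7.9]{Steinberg}). This yields $g \in G(K)$ whose
semisimple part is conjugate to $f(x)$; as $f(x)$ is regular, $g$ is
semisimple. We now take $T' := C_G(g)$ and $Z := f^{-1}(g)$.
\end{proof}

Since $G$ is split and $K$ is $p$-closed, $\Gamma_K$ acts on the
characters of $T'$ through a $p$-subgroup of $W$. So $T'$ has a split
subtorus $T_0$ of codimension at most $e_p$. By Lemma \ref{lem:formal}
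(ii), $Z$ has the same index as $Z/T_0$, which is a torsor under a torus
of dimension at most $e_p$. This torus has a smooth projective
equivariant compactification (see \cite{CHS}). Twisting it yields a
smooth projective variety $Y$ which contains $Z/T_0$ as a dense open
subset, and satisfies $\chi(Y,\cO_Y) = 1$. We have
$\ind(Z/T_0) = \ind(Y)$ by \cite[Prop.~6.8]{GLL}, and
$v_p(\ind(Y)) \leq e_p/(p-1)$ by the first case of Lemma \ref{lem:todd}.
As $\ind(X)$ divides $\ind(Z)$, this proves (\ref{eqn:upper}), and hence
Theorem \ref{thm:split}.

\section{Proof of Theorem \ref{thm:gen}}
\label{sec:gen}

If $G$ is linear, then $G^0$ splits over a finite extension of $k$. So
$\tau(G)$ is finite by Theorem \ref{thm:split} and Lemma \ref{lem:formal}
(iii). The implication (ii)$\Rightarrow$(i) follows in the same way. For
the converses, we need two lemmas.

\begin{lemma}\label{lem:ab}
If $G$ is not linear, then every prime power $\ell^r$ divides $\tau(G)$.
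\end{lemma}

\begin{proof}
By Chevalley's structure theorem and Lemma \ref{lem:formal} (i), (iv), we
may assume that $k = \bar{k}$ and $G$ is a nonzero abelian variety $A$.
Embed $A[\ell^r]$ in some $\GL_n$, and let $K$ be the function field of
$\GL_n/A[\ell^r]$. The generic $A[\ell^r]$-torsor gives a class
$\gamma \in H^1(K,A)$ killed by $\ell^r$. As $K$ is unirational,
$A(K) = A(k)$ is divisible, and hence $H^1(K,A[\ell])$ injects into
$H^1(K,A)$. Now $\ell^{r-1} \gamma$ is the image of the class of the
generic fiber of $\GL_n/A[\ell^{r-1}] \to \GL_n/A[\ell^r]$. This
$A[\ell]$-torsor is the spectrum of a field, and hence is nontrivial. So
$\gamma$ has order $\ell^r$. This order divides the index of the
corresponding torsor.
\end{proof}

\begin{lemma}\label{lem:wound}
Assume that $k$ is separably closed of characteristic $p > 0$. If $G$ is
connected, linear and not split, then $p$ divides $\tau(G)$.
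\end{lemma}

\begin{proof}
We use Tits's theory of wound unipotent groups, as presented in
\cite[App.~B]{CGP}. Put $K := k(\!(t)\!)$. Every finite extension of $K$
of degree $e$ prime to $p$ is of the form $L = k(\!(u)\!)$, where
$u^e = t$. Denote by $v$ its valuation and by $\cO$ its valuation ring.
We construct a homogeneous variety having no point over any such $L$.

Consider first a nontrivial wound smooth connected unipotent group $U$.
It has a nontrivial smooth connected central subgroup $Z$, killed by $p$
and such that $U/Z$ is wound \cite[B.3.2]{CGP}. Moreover, $Z$ is the
kernel of a $p$-polynomial $F : \bG_a^n \to \bG_a$ whose principal part
$\sum_i c_i x_i^{q_i}$ has no nontrivial zero in $k^n$
\cite[B.1.7, B.1.13]{CGP}. As $Z$ is not a vector group, all the $q_i$
are divisible by $p$. For $x \in L^n \setminus \cO^n$, it follows that
\[ v(F(x)) = \min_i \, q_i \, v(x_i) \]
is a negative multiple of $p$. This has two consequences. First, the
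$Z_K$-torsor $X_0$ with equation $F(x) = t^{-1}$ has no $L$-point.
Second, $Z(L) = Z(\cO)$. The map $U(\cO) \to (U/Z)(\cO)$ is onto, since
$Z$ is smooth and $\cO$ is strictly henselian. By induction on the
dimension, we get $U(L) = U(\cO)$, and $U(L) \to (U/Z)(L)$ is onto. So
any $L$-point of the $U_K$-torsor $X_1 := U \times^Z X_0$ could be
translated into $X_0$. Thus, $X_1(L)$ is empty.

We now turn to $G$. Dividing by its largest split unipotent normal
subgroup, we may assume that its $k$-unipotent radical $R$ is wound. Let
$T$ be a maximal torus, with centralizer $C$. Then $R \subset C$ by
\cite[B.4.4]{CGP}, and $C/R$ is commutative and pseudo-reductive by
\cite[Prop.~1.2.4]{CGP}. So $C$ contains no copy of $\bG_a$. As every
extension of $\bG_a$ by $T$ splits, the unipotent group $U := C/T$ is
wound. It is nontrivial: otherwise $G$ is pseudo-reductive and its Cartan
subgroups are tori, so that $G$ is reductive by \cite[Thm.~11.1.1]{CGP},
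and hence split.

A general cocharacter of $T$ defines a pseudo-parabolic subgroup
$P \subset G$ which maps onto $C$, and hence onto $U$. Put
$X := G \times^P X_1$. Since $L/k$ is separable, $P_L$ is
pseudo-parabolic in $G_L$, and therefore $G(L) \to (G/P)(L)$ is onto
\cite[Lem.~C.2.1]{CGP}. As above, it follows that $X(L)$ is empty.
\end{proof}

Lemma \ref{lem:ab} completes the proof of the first assertion of Theorem
\ref{thm:gen}. Now assume (i), i.e., $\ell \nmid \tau(G)$. Then $G$ is
linear by that lemma. Over a suitable extension of $\bar{k}$, there is a
Galois field extension with group $\pi_0(G_{\bar{k}})$. Its spectrum is a
homogeneous variety of index $|\pi_0(G)|$, and so this number is prime to
$\ell$. Also, $|W|$ is prime to $\ell$ by Lemma \ref{lem:formal} (i),
(iv) and Theorem \ref{thm:split}.

Let $T$ be a maximal torus of $G$, and $k'$ its minimal splitting field.
Suppose that $\Gal(k'/k)$ has a subgroup $P$ of order $\ell$. Take
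$\Omega = P$, and let $c$ be the multiplication by a generator. Then
$M(\Omega)_\bQ$ is the only nontrivial simple $\bQ P$-module, and hence
occurs in the rational character module of $T$. So $\ell$ divides
$\tau(G)$ by Lemmas \ref{lem:norm} and \ref{lem:formal} (v), a
contradiction. Thus, $[k':k]$ is prime to $\ell$.

The group $G^0$ splits over a finite purely inseparable extension of
$k'$. This yields (ii) if $\ell \neq p$. If $\ell = p$, then $G^0_{k_s}$
is split by Lemmas \ref{lem:formal} (iv) and \ref{lem:wound}. Its
unipotent radical descends to $k'$, and is split over $k'$ by
\cite[B.3.4]{CGP}. The quotient is a reductive $k'$-group with a split
maximal torus. So $G^0_{k'}$ is split, and Theorem \ref{thm:gen} is
proved.

Finally, if $\tau(G) = 1$, then the above applies to every prime. So $G$
is connected and linear, $W$ is trivial, $k' = k$, and $G$ is split.
Together with Rosenlicht's theorem, this proves Corollary \ref{cor:vs}.
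The variety used above to detect $\pi_0(G)$ is integral, and so the
corollary remains true if homogeneous varieties are required to be
integral, as in \cite{BP}.

\begin{remark}\label{rem:final}
If a gerbe carries a faithful vector bundle of rank $n$, then its frame
bundle is a $\GL_n$-homogeneous variety having points over the same
fields. All $\GL_n$-homogeneous varieties arise in this way. So the index
of such a gerbe divides $n!$, and no smaller integer has this property.
Likewise, the conjugacy class of an endomorphism of $\bP^n$ in
characteristic $0$ is a $\PGL_{n+1}$-homogeneous variety over its field
of moduli. Hence the greatest common divisor of the degrees of its fields
of definition over the field of moduli divides $(n+1)!$.

Two questions are not settled here: the exact value of $\tau(G)$ for
non-split $G$, and the best bound for the degree of a single closed point
on a homogeneous variety.
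\end{remark}

\end{document}
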